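\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}

\begin{document}

\title{Kodaira Dimension Zero and Fiber Sums with Triple Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the symplectic four-manifolds with $c_1=0$ and $b_1=0$ which arise from a normal crossings symplectic sum. Such a manifold is diffeomorphic to the K3 surface or to the minimal model of one of the summands. There is no restriction on the summands, the gluing curves or the gluing maps. The result follows from a symplectic analogue of the theorem of Kulikov and Persson--Pinkham on degenerations of K3 surfaces.
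\end{abstract}

\maketitle

\section{Introduction}

The known minimal symplectic four-manifolds of Kodaira dimension $0$ are the K3 surface, the Enriques surface and the orientable $T^2$-bundles over $T^2$. Any other example has the rational homology of one of these \cite{B,L2}, and it is natural to search for one by surgery. Usher \cite{U} proved that the sum of two manifolds along a surface of positive genus gives nothing new. Dorfmeister \cite{D} treated sums along spheres, where the Enriques surface appears as the blow-down of a $-4$-sphere.

There is a much more general sum, in which any number of manifolds are glued along curves that are allowed to cross. It was suggested by Gromov and constructed by Farajzadeh Tehrani, McLean and Zinger \cite{TMZ}, after work of Symington \cite{S1} on three summands. It is the symplectic counterpart of smoothing a normal crossings surface. When there are triple points, the gluing cannot be done one curve at a time, so \cite{U} and \cite{D} do not apply. We show that this construction produces no new K3 surface.

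\begin{theorem}\label{main}
Let $M$ be a normal crossings sum of symplectic four-manifolds $X_1,\dots,X_N$ with dual complex $\Gamma$. Assume that $c_1(M)=0$ and $H^1(\Gamma;\Q)=0$. Then one of the following holds:
\begin{enumerate}
\item Every $X_v$ is rational or ruled, and $M$ is diffeomorphic to the K3 surface or to a $T^2$-bundle over $T^2$.
\item Exactly one $X_v$ is not rational or ruled, and $M$ is diffeomorphic to its minimal model.
\end{enumerate}
\end{theorem}

The regions of $M$ coming from the summands are connected, so $b_1(\Gamma)\le b_1(M)$. The condition on $\Gamma$ therefore holds whenever $b_1(M)=0$. A K\"ahler surface with $c_1=0$ and $b_1=0$ is a K3 surface, and we obtain:

\begin{cor}
Let $M$ be a normal crossings sum of K\"ahler surfaces along arbitrary symplectic curves. If $c_1(M)=0$ and $b_1(M)=0$, then $M$ is diffeomorphic to the K3 surface.
\end{cor}

The main step is to remove all summands which do not contribute to $M$.

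\begin{theorem}\label{kulikov}
Under the assumptions of Theorem \ref{main}, the smooth manifold $M$ can also be glued from symplectic pairs $(X'_v,D'_v)$ with
\[
K_{X'_v}+[D'_v]=0\quad\text{in }H^2(X'_v;\Q),
\]
and with a dual complex homotopy equivalent to $\Gamma$. The $X'_v$ are obtained from the $X_v$ by discarding some rational or ruled summands and blowing the others up and down.
\end{theorem}

For holomorphic degenerations, this is the theorem of Kulikov \cite{Ku} and Persson--Pinkham \cite{PP}. We cannot apply their result, since our summands and curves need not be complex and there is no complex threefold containing them. The idea of the proof is borrowed from the minimal model program with scaling for a semistable threefold; see \cite{KM} for the background. We run this program on the summands alone, using pseudoholomorphic curves, and realize each flip or contraction by moving the cuts inside the fixed manifold $M$. Two further ideas come from earlier work. Usher \cite{U} observed that $K+[V]$ is a multiple of $[V]$ in both summands of a Calabi--Yau sum; equation \eqref{K} below is the version with several summands. Our first move extends Gompf's transfer of an exceptional sphere across a sum (Lemma 5.1 of \cite{G}), which is also central in \cite{D}.

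Section \ref{pre} recalls the sum and the facts on curves which we need. Section \ref{models} enlarges the class of decompositions to allow orbifold points. Theorem \ref{kulikov} is proved in Section \ref{red} and Theorem \ref{main} in Section \ref{final}.

The results do not classify all manifolds of Kodaira dimension $0$. We also leave open the sums with $b_1(\Gamma)>0$, those in which $c_1(M)$ has order two, and those for which $M$ is not minimal.

\section{Preliminaries\label{pre}}

Manifolds are connected and oriented. We identify curves with their homology classes and these with their Poincar\'e duals.

\subsection{Normal crossings sums}

A \emph{divisor} in a closed symplectic four-manifold is a finite, possibly empty, union of closed connected embedded symplectic surfaces. These meet transversely and positively, and no three pass through a point.

Let $(X_v,D_v)$, $1\le v\le N$, be manifolds with divisors, called the \emph{pieces}. Identify the surfaces in the $D_v$ in pairs by symplectomorphisms. We require the resulting space to be connected and to look like $\{xy=0\}$ or $\{xyz=0\}$ in $\mathbb C^3$ near each identified point, with different branches in different pieces. The identified surfaces are the \emph{double curves}. The dual complex $\Gamma$ has a vertex for each piece, an edge for each double curve and a triangle for each triple point.

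Let $C$ be a double curve between $X_v$ and $X_w$ containing $n(C)$ triple points. Write $C_v^2$ and $C_w^2$ for its two self-intersection numbers. The smoothing condition of \cite{TMZ} is
\begin{equation}\label{triple}
C_v^2+C_w^2=-n(C).
\end{equation}
The sum $M$ is a symplectic manifold modelled on $\{xy=\lambda\}$ and $\{xyz=\lambda\}$ near the double curves. It depends on gluing data, which we allow to be arbitrary. Only two properties of the construction are used.

\begin{itemize}
\item[(S1)] $M$ is a union of regions $M_v$, where $M_v$ is $X_v$ minus a regular neighborhood of $D_v$. Two regions meet along \emph{walls}, one for each double curve. A wall carries a free circle action. We denote its orbit by $\mu_{vw}$ when it is oriented as the meridian of the curve in $X_v$, so that $\mu_{wv}=-\mu_{vw}$. For each triple point, three walls meet along a torus, called a \emph{corner}. Near a corner their circle actions generate a free $T^2$-action. Any two of the orbits form a basis of $H_1(T^2)$, and
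\[
\mu_{vw}+\mu_{wk}+\mu_{kv}=0.
\]
\item[(S2)] The almost complex structure of $M$ is homotopic to one which agrees with that of $X_v$ on $M_v$ and is invariant under these actions near the walls.
\end{itemize}

\subsection{Toric notation}\label{toric}

We use the usual dictionary between torus actions and fans; see \cite{S2}. A neighborhood of a linear chain of spheres $C_1,\dots,C_m$ carries a $T^2$-action. It is described by primitive vectors $\rho_0,\dots,\rho_{m+1}\in\Z^2$ turning in one direction, with consecutive vectors forming a basis and
\[
\rho_{i-1}+\rho_{i+1}=-C_i^2\,\rho_i .
\]
The \emph{end vectors} $\rho_0,\rho_{m+1}$ belong to normal discs at the two ends. If $\theta$ is the total angle from $\rho_0$ to $\rho_{m+1}$, then the intersection form of the chain is degenerate exactly when $\theta\in\pi\Z$. Its $b^+$ is the number of positive multiples of $\pi$ smaller than $\theta$.

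A cyclic quotient singularity of order $r$ is given by a cone $\langle u,\mu\rangle$ with $|\det(u,\mu)|=r$. Its minimal resolution is a chain of spheres $E_1,\dots,E_k$ of square at most $-2$, numbered starting from $u$. Their vectors are
\begin{equation}\label{pq}
\rho_i=\frac{q_iu+p_i\mu}{r},\qquad 1=p_1<\dots<p_k<r,\quad r>q_1>\dots>q_k=1.
\end{equation}
If $A$ is the negative of the intersection matrix, then $A^{-1}$ has positive entries and $(A^{-1})_{ii}=p_iq_i/r$.

\subsection{Curves}

Let $Y$ be a closed symplectic four-manifold with canonical class $K$ and a divisor $B$. We call $Y$ \emph{uniruled} if it is rational or ruled. An \emph{exceptional class} is the class of an embedded symplectic $-1$-sphere. A tamed almost complex structure $J$ is \emph{adapted} if it makes $B$ holomorphic, is integrable near the nodes of $B$, and is otherwise generic. A class is \emph{nef} if it pairs non-negatively with every $J$-curve. The following facts are standard.

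\begin{itemize}
\item[(C1)] An irreducible $J$-curve not contained in $B$ has non-negative square or is an exceptional sphere. If it is rational, then $K\cdot C<0$. Every exceptional class is represented by a connected union of rational $J$-curves \cite{M1}.
\item[(C2)] Suppose $Y$ is not uniruled. Then a positive multiple of $K$ is represented by a possibly empty $J$-curve (\cite{T,LL2}; see also Section 2 of \cite{Z}). Hence $K\cdot\omega\ge0$, and $K\cdot z\ge0$ for nef $z$. There are finitely many exceptional classes, they are pairwise orthogonal, and the minimal model is unique \cite{M2}.
\item[(C3)] Suppose $Y$ is uniruled. Then $b^+=1$. The \emph{forward cone} is the component of $\{x^2>0\}$ containing $[\omega]$. Two nonzero classes in its closure pair positively unless they are proportional and of square zero. On a compact subset of the open cone, only finitely many exceptional classes take a value $\le1$.
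\end{itemize}

We also use Zhang's cone theorem (Theorem 1.1 of \cite{Z}). It states that, for any tamed $J$, the closed cone of curves is generated by its part with $K\ge0$ together with extremal rational curves. Each of these is an exceptional sphere, a fiber of an $S^2$-bundle, or a line in $\CP^2$.

\begin{lemma}\label{fiber}
Let $Y$ be uniruled and let $L\neq0$ be a real class in the closed forward cone. Assume $L^2=0$, $K\cdot L<0$ and $L\cdot E\ge0$ for all exceptional classes $E$. Then $L$ is a positive multiple of the class $f$ of an embedded symplectic sphere of square zero.
\end{lemma}

\begin{proof}
Take $B=\emptyset$. Then $L$ is nef by (C1) and (C3). By the wall crossing formula \cite{LL1} and \cite{T}, every rational class in the forward cone has a multiple represented by a $J$-curve. So $L$ lies in the closed cone of curves. Decompose $L$ by the cone theorem. Since $K\cdot L<0$, an extremal rational curve $R$ occurs, and $L^2=0$ gives $L\cdot R=0$. By (C3), $R$ is not a line, and if $R$ is a fiber then $L$ is a multiple of it. If $R$ is exceptional, blow it down and use induction on $b_2$.
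\end{proof}

\subsection{Kodaira dimension zero}

Symplectic Kodaira dimension depends only on the oriented diffeomorphism type \cite{L1}. A symplectic four-manifold with $c_1=0$ is spin, hence minimal, and has Kodaira dimension $0$. By \cite{B,L2} its Euler characteristic is $0$ or $24$. In the first case $b_1\ge2$.

\begin{theorem}[Usher \cite{U}]\label{usher}
Let $M=Z_1\#_TZ_2$ be a relatively minimal symplectic sum along a surface of positive genus, with Kodaira dimension $0$. Assume that neither $Z_i$ is an $S^2$-bundle with $T$ a section. Then $M$ is diffeomorphic to the K3 surface, the Enriques surface or a $T^2$-bundle over $T^2$.
\end{theorem}

\section{Models\label{models}}

From now on $M$ is as in Theorem \ref{main}. Removing a piece can create singularities. For example, a piece $\CP^2$ glued along two lines meets its neighbors in $-2$-spheres, which must then be contracted. We therefore work with orbifold pieces.

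\subsection{The definition}

Consider a decomposition of $M$ as in (S1), but allow the circle actions to have exceptional orbits in the interior of the walls. Collapsing the orbits on $\partial M_v$ gives an orbifold $X_v$ with a union $D_v$ of double curves. An exceptional orbit gives a singular point on a double curve. Its cone is $\langle u,\mu_{vw}\rangle$ in $X_v$ and $\langle u,\mu_{wv}\rangle$ in $X_w$, where $u$ is the meridian of the orbit.

Let $Y_v$ be the minimal resolution of $X_v$. The spheres over the singular points are called \emph{chain curves}. Let $B_v\subset Y_v$ be the union of the double curves and the chain curves.

We identify $H^2(X_v;\R)$ with the classes on $Y_v$ orthogonal to all chain curves. For a curve $C$ other than a chain curve, let $\bar C$ be its orthogonal projection. It is $C$ plus a non-negative combination of chain curves. For a double curve, $C_v^2$ now means $\bar C^2$ computed in $Y_v$. Formula \eqref{triple} still holds. Indeed, the two numbers are the relative Euler numbers of the wall seen from opposite sides, and the boundary sections used for them differ by one fiber at each corner.

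A collection $L=(L_v)$ with $L_v\in H^2(X_v;\R)$ is \emph{matched} if $L_v\cdot C=L_w\cdot C$ for every double curve $C$ between $X_v$ and $X_w$. The matched classes form a vector space $\cP$.

\begin{definition}\label{model}
A \emph{model} of $M$ is such a decomposition with the following data.
\begin{itemize}
\item[(M1)] Each $Y_v$ has a symplectic form for which $B_v$, with its given orientation, is a divisor.
\item[(M2)] There are integers $a_v$ with the following properties. Give a double curve between $X_v$ and $X_w$ the \emph{weight} $\ell=a_w-a_v$ in $Y_v$. At each of its singular points, the linear function $\ell$ with $\ell(u)=1$ and $\ell(\mu_{vw})=a_w-a_v$ is integral. If the chain curves are given the weights $\ell(\rho_i)$, then
\begin{equation}\label{K}
K_{Y_v}=\sum_{C\subset B_v}(\ell(C)-1)\,C\quad\text{in }H^2(Y_v;\Q).
\end{equation}
\item[(M3)] There is a \emph{positive} class $H\in\cP$. This means that each $H_v$ is positive on the double curves and on the exceptional classes of $Y_v$, and lies in the open forward cone if $Y_v$ is uniruled.
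\end{itemize}
\end{definition}

The symplectic forms in (M1) need not match and need not represent $H$. By (C2) and (C3), positivity is an open condition on $\cP$.

Applied to a sphere $C_i$ in a linear part of $B_v$, adjunction and \eqref{K} give
\[
\ell(C_{i-1})+\ell(C_{i+1})=-C_i^2\,\ell(C_i),
\]
where a missing neighbor has weight $1$. So along such a chain the weights are the values of one integral linear function $\ell$ on the vectors of Section \ref{toric}. It equals $1$ on the end vector at a free end.

\begin{lemma}
The given normal crossings sum is a model of $M$.
\end{lemma}

\begin{proof}
The classes of the symplectic forms satisfy (M3). For (M2), choose a nowhere vanishing section $\tau$ of the canonical bundle of $M$. By (S2), the circle action on a wall trivializes this bundle along each orbit. Let $\ell(\mu_{vw})$ be the winding number of $\tau$ in this trivialization. It changes sign when the orbit is reversed, and it is additive on $H_1(T^2)$ at a corner. It is therefore an integral cocycle on $\Gamma$. The group $H^1(\Gamma;\Z)$ is torsion free and hence zero, so $\ell(\mu_{vw})=a_w-a_v$ for some integers $a_v$.

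Near a double curve $\{z=0\}$ of $X_v$ the invariant trivialization is $z^{-1}dz\wedge dz'$. Thus $\tau|_{M_v}$ winds $\ell-1$ times around the meridian with respect to $dz\wedge dz'$. This is \eqref{K}.
\end{proof}

\subsection{Splitting of the canonical class}

For each piece $X_j$ define a class $\xi_j$ as follows. On $X_v$ with $v\ne j$, it is the sum of the $\bar C$ over the double curves $C$ between $X_v$ and $X_j$. On $X_j$ it is $-\bar D_j$. Double curves between the same two pieces are disjoint, and \eqref{triple} shows that $\xi_j$ is matched. We have $\sum_j\xi_j=0$. For a double curve $C$ between $X_v$ and $X_w$,
\begin{equation}\label{signs}
\xi_v\cdot C=C_w^2,\qquad \xi_w\cdot C=C_v^2,\qquad \xi_j\cdot C\ge0\quad(j\ne v,w).
\end{equation}

Let $\Delta_v=D_v+\sum(1-q_i/r)E_i$, the sum running over the chain curves. In $\bar D_v$ the curve $E_i$ has coefficient $p_i/r$. Hence \eqref{pq} and \eqref{K} show that
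\begin{equation}\label{cK}
\cK:=(K_{Y_v}+\Delta_v)_v=\sum_ja_j\xi_j .
\end{equation}
In particular $\cK$ is matched. If a double curve $C$ has genus $g$ and singular points of orders $r_i$, then adjunction gives
\begin{equation}\label{adj}
\cK\cdot C=2g-2+n(C)+\sum_i\left(1-\frac1{r_i}\right).
\end{equation}

\subsection{Moving the walls}\label{redraw}

Suppose $T^2$ acts on an open set of $M$ with quotient a planar domain, and that the walls there are the preimages of arcs. The boundary arcs of the domain are labelled by the vectors of their stabilizers. The walls form a trivalent graph labelled by the $\mu_{vw}$. Over a complementary region of the graph, the piece is toric. Its fan is the list of labels read around the region.

Within a compact set we may replace the graph by another labelled graph. The new labels must satisfy the corner relation at each vertex, and consecutive labels around a region must span a strictly convex cone with the correct orientation. This gives a new decomposition of the \emph{same} manifold $M$. The pieces change according to their fans.

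In all cases below, the change in $(Y_v,B_v)$ is a composition of three operations:
\begin{itemize}
\item blowing up a node of $B_v$ and adding the new curve, with the sum of the two weights;
\item blowing down an exceptional sphere which lies in a linear part of $B_v$, or which meets $B_v$ once;
\item omitting a curve of weight $1$ from $B_v$.
\end{itemize}
These can be done symplectically and they preserve \eqref{K}. The new singular points lie on boundary arcs with $\ell=1$, where $\ell$ is the integral function already defined on that torus. So (M1) and (M2) persist with the same $a_v$. Only (M3) will need proof.

\section{Reduction to a Kulikov model\label{red}}

The \emph{complexity} of a model is the pair
\[
\Bigl(\#\text{pieces}+\#\text{corners},\ \sum(r-1)\Bigr),
\]
ordered lexicographically. The sum runs over the orders of the exceptional orbits.

\begin{prop}\label{step}
If the $a_v$ are not all equal, then $M$ has a model of smaller complexity. It is obtained by discarding at most one piece, which is uniruled, and blowing the other $Y_v$ up and down. The homotopy type of the dual complex is unchanged.
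\end{prop}

This proves Theorem \ref{kulikov}. Indeed, after finitely many steps all $a_v$ are equal. Then $\ell(\mu_{vw})=0$ on every wall. An integral function with $\ell(u)=1$ and $\ell(\mu)=0$ exists only if $u,\mu$ is a basis. So there are no singular points, and \eqref{K} reads $K+[D_v]=0$.

The rest of the section proves Proposition \ref{step}. Fix an adapted $J$ on each $Y_v$.

\subsection{The first degeneration}

A class $z\in H^2(X_v;\Q)$ defines a linear functional on $\cP$. We choose the positive class $H$ generically, so that:
\begin{itemize}
\item[(G)] for every $t$, the functionals of this form which vanish on $H+t\cK$, taken over all pieces, span a space of dimension at most one.
\end{itemize}
This is possible because each of the countably many independent pairs $\phi,\psi$ excludes only the proper subspace $(\ker\phi\cap\ker\psi)+\R\cK$.

The class $H+t\cK$ is not positive for all $t\ge0$. To see this, choose a piece with $a_v$ maximal which has a neighbor with smaller $a_w$. By \eqref{cK}, $P=-\cK_v$ is a nonzero non-negative combination of the $\bar C$, for $C$ a double curve. Thus $K_{Y_v}=-P-\Delta_v$ has negative area and $Y_v$ is uniruled. Positivity for all $t$ would give $H_v\cdot P-tP^2>0$ for all $t$, and so $P^2\le0$. But then $(H_v-tP)^2<0$ for large $t$.

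Let $t>0$ be the first value at which positivity fails, and put $L=H+t\cK$. We use the following terms.
\begin{itemize}
\item A rational class $z$ on a piece is \emph{null} if $L\cdot z=0$ and $H\cdot z>0$. Then $\cK\cdot z<0$.
\item A \emph{null curve} is a curve $C$ with $L\cdot C=0$ which is a double curve or an exceptional $J$-sphere not contained in $B_v$. In the second case it is \emph{interior}. In both cases $\bar C$ is null.
\item A piece is \emph{big} if $Y_v$ is not uniruled or $L_v^2>0$.
\end{itemize}

\begin{lemma}\label{big}
In a big piece, every null curve has $\bar C^2<0$. Every exceptional class $E$ with $L\cdot E=0$ is a non-negative combination of null curves and chain curves, and a null curve occurs in it.
\end{lemma}

\begin{proof}
If $Y_v$ is uniruled, the first claim follows from (C3). Otherwise, suppose $\bar C^2\ge0$. Then $\bar C$ is nef and $K\cdot\bar C=\cK\cdot\bar C-\Delta_v\cdot\bar C<0$, which contradicts (C2).

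Represent $E$ by rational $J$-curves. Consider a component outside $B_v$ of non-negative square. It has $L\cdot C>0$ in the uniruled case, and it cannot occur in the other case by (C1) and (C2). On all remaining components $L$ is non-negative. So every component is a null curve or a chain curve. Chain curves have $K\cdot C\ge0$, whereas $K\cdot E=-1$.
\end{proof}

\begin{lemma}\label{interior}
Let $C\subset Y_v$ be an interior null curve with $\bar C^2\le0$. Then $C$ meets $B_v$ exactly once, on the first curve $E_1$ of a chain. Moreover $\ell(E_1)=0$ and $\bar C^2<0$. At most one such $C$ is attached to the chains of a given double curve.
\end{lemma}

\begin{proof}
Since $K\cdot C=-1$ and $\cK\cdot C<0$, we have $\Delta_v\cdot C<1$. So $C$ misses $D_v$. Let $c_i\ge0$ be its intersection numbers with the chain curves. By Section \ref{toric},
\[
1>\bar C^2+\Delta_v\cdot C\ge-1+\sum_ic_i\left(\frac{p_iq_i}{r}+1-\frac{q_i}{r}\right)\ge-1+\sum_ic_i .
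\]
Hence $\sum c_i\le1$. By \eqref{K} and $K\cdot C=-1$, the curve $C$ meets one chain curve $E_i$, and $\ell(\rho_i)=0$. Since $\ell$ is integral and $\ell(u)=1$, the vectors $u,\rho_i$ form a basis. Thus $p_i=1$, so $i=1$ and $\bar C^2=-1+q_1/r<0$.

Suppose $C\neq C'$ are both attached to chains of the double curve $F$. The class
\[
\gamma=(\bar F\cdot C')\,\bar C-(\bar F\cdot C)\,\bar C'
\]
is orthogonal to all double curves of $X_v$. So it extends by zero to an element of $\cP$. We have $L\cdot\gamma=0$, so by (G) the functional of $\gamma$ is a multiple of that of $\bar C$. The first vanishes on $\xi_v$ and the second does not. Hence the functional of $\gamma$ is zero, and $\gamma^2=0$. But $\bar C^2$ and $\bar C'^2$ are negative and $\bar C\cdot\bar C'\ge0$, so $\gamma^2<0$.
\end{proof}

By (G), all null classes define positively proportional functionals. Hence the set
\[
I=\{j:\ \xi_j\cdot z<0\}
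\]
is the same for all null classes $z$. It is not empty, because $\sum\xi_j=0$ and $\cK\cdot z\ne0$.

An interior null curve in $Y_v$ gives $I=\{v\}$. So does a piece $X_v$ which is not big, since it contains a null class pairing non-negatively with its double curves. If $L_v=0$, take a rational class near $H_v$. If $L_v\neq0$, then $t\,\cK_v\cdot L_v=-H_v\cdot L_v<0$. Hence $K\cdot L_v<0$, and we take the class $f$ of Lemma \ref{fiber}.

As $L$ is not positive, Lemma \ref{big} shows that there is a null curve or a piece which is not big. Together with \eqref{signs}, this leaves two possibilities.
\begin{itemize}
\item $I=\{v,w\}$. All pieces are big. The null curves are double curves between $X_v$ and $X_w$, with negative square on both sides.
\item $I=\{v\}$. All pieces other than $X_v$ are big. Every interior null curve lies in $Y_v$. Every null double curve lies between $X_v$ and some $X_w$, with $C_v^2\ge0$ and $C_w^2<0$.
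\end{itemize}
The second possibility splits into three cases, according as $X_v$ is big, $L_v$ is nonzero of square zero, or $L_v=0$. We will verify (M3) with the next lemma.

\begin{lemma}\label{descend}
Modify a big piece by blowing down null curves and chain curves and by omitting curves from $B_v$. Assume that every null curve and chain curve is contracted or becomes a sphere of square at most $-2$. Assume also that no null curve remains a double curve. Then $L_v$ descends to a class satisfying the conditions in {\rm(M3)}.
\end{lemma}

\begin{proof}
Only the exceptional classes need checking. An exceptional class $E$ of the new piece is also one of $Y_v$, so $L\cdot E\ge0$. If $L\cdot E=0$, push forward the decomposition of Lemma \ref{big}. This writes $E$ as a non-negative combination of spheres of square at most $-2$, which contradicts $K\cdot E=-1$.
\end{proof}

\subsection{$I=\{v\}$ and $X_v$ is big}

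By Lemma \ref{big} all null curves are interior. They are disjoint: two which met would have a sum of non-negative square, contradicting (C2) or (C3). By Lemma \ref{interior} they are attached to different chains. We perform the following move at each of them.

Let $C$ be attached over a double curve between $X_v$ and $X_w$. Choose coordinates with $u=(1,0)$ and $\rho_1=(0,1)$, so that $\ell$ is the first coordinate. Then $\mu_{vw}=(-q,r)$ with $0<q<r$. The torus action near the chain extends over a neighborhood of $C$. The curve $C$ has vector $u$, and the next vector is $u'=u-\rho_1=(1,-1)$, with $\ell(u')=1$.

In the quotient of this part of $M$, two boundary arcs labelled $u$ and $u'$ meet at a fixed point in $M_v$. The wall ends on the first arc. Move its end past the fixed point to the second arc. The order of the exceptional orbit becomes
\[
\det(u',\mu_{vw})=r-q,
\]
which lies strictly between $0$ and $r$.

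In $Y_v$, the move blows down $C$ and then any $-1$-curves which appear in the chain. On the other side, $u'$ is the first vector in the resolution of $\langle u,\mu_{wv}\rangle$. So $Y_w$ is unchanged, and the first curve of its chain, which has weight $1$, is omitted from $B_w$. By Lemma \ref{descend}, $L$ is positive on the new model. The complexity has dropped.

\subsection{$I=\{v,w\}$}

Let $C$ be a null curve. By \eqref{adj} it is a sphere with $n(C)\le1$. Both of its squares are negative, so \eqref{triple} gives $n(C)=1$ and shows that they are not integers. By \eqref{adj} again, $C$ has exactly one singular point. Its wall is a solid torus, and the torus action at the corner extends over it.

Let $X_k$ be the third piece at the corner. Write the vector $u$ of the singular point as
\[
u=\alpha\mu_{kv}+\beta\mu_{kw}.
\]
The inequality $C_v^2<0$ says that $\mu_{vw}=\mu_{kw}-\mu_{kv}$ is a positive combination of $u$ and $\mu_{vk}$. This gives $\beta>0$. In the same way $\alpha>0$. We may therefore delete the wall of $C$ and its corner, and extend the other two walls to the boundary arc labelled $u$. Do this for each null curve. The dual complex changes by elementary collapses, and the number of corners drops.

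In $X_v$ and $X_w$ the null curves are contracted, and Lemma \ref{descend} applies. In $X_k$ the vector $u$ is inserted into the cone $\langle\mu_{kv},\mu_{kw}\rangle$. So $Y_k$ is blown up over a node. The curve $C^+$ with vector $u$ has weight $1$ and is omitted from $B_k$. It meets the two double curves with multiplicities $1/\beta$ and $1/\alpha$. Thus the class $\cK'$ of the new model satisfies
\[
\cK'\cdot C^+=\frac{a_v-a_k}{\beta}+\frac{a_w-a_k}{\alpha}=\frac{\ell(u)}{\alpha\beta}>0 .
\]

The old piece $Y_k$ has no null curves. Blow up its $J$ at the nodes, and represent an exceptional class $E$ of the new piece by rational curves. Pushing these forward to $Y_k$ and arguing as in Lemma \ref{big}, we find $L\cdot E\ge0$. Equality forces $E$ to be a non-negative combination of chain curves and curves $C^+$. In that case some $C^+$ occurs, since $K\cdot E=-1$, and so $\cK'\cdot E>0$. By the finiteness in (C2) and (C3), the class $L+\varepsilon\cK'$ is positive for small $\varepsilon>0$.

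\subsection{$L_v\ne0$ and $L_v^2=0$}

Here $L_v$ is a multiple of the class $f$ of Lemma \ref{fiber}. This class is nef and orthogonal to the chain curves. We have $\cK\cdot f=-2+D_v\cdot f<0$, while $D_v\cdot f\neq0$ by \eqref{cK}. So exactly one double curve $S$ has $S\cdot f\ne0$, and $S\cdot f=1$. If $X_k$ is the piece across $S$, then \eqref{cK} gives $a_k-a_v=-1$. Thus $S$ has weight $1$ in $Y_k$.

Through every point of $Y_v$ there is a connected rational $J$-curve in the class $f$ \cite{M1}. We claim that none of these is reducible. Suppose $\Phi$ is. Its components are orthogonal to the primitive class $f$ and have negative square. So they are chain curves or null curves.

Assume first that $\Phi$ contains a double curve $F$. Since $F_v^2\ge0$, the class $\bar F$ is a multiple of $f$. Any other null curve is then disjoint from $F$ and its chains. So $\Phi$ consists of $F$ and these chains. The curve $S$ misses the chains of $F$, so $F$ has multiplicity one in $\Phi$. Hence $K\cdot\Phi\ge K\cdot F\ge-1$, which contradicts $K\cdot f=-2$.

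Otherwise all null curves in $\Phi$ are interior, and they have $\bar C^2\le0$ by (C3). By Lemma \ref{interior} each is attached to a chain. This chain lies in $\Phi$, so its double curve meets $\Phi$ and must be $S$. By the same lemma there is at most one such curve, and it has $\bar C^2<0$. The support of $\Phi$ is then negative definite, contradicting $f^2=0$. This proves the claim.

It follows that $Y_v$ is an $S^2$-bundle whose fibers are the curves in class $f$ \cite{M1}. There are no chain curves, $S$ is a section, and the other double curves are fibers $F_1,\dots,F_m$. Thus $M_v$ is a disc bundle over $S$ minus $m$ discs. By \eqref{triple}, $F_i$ is a $-1$-sphere in the neighboring piece $X_{w_i}$.

Merge $M_v$ into $M_k$. Near $F_i$ the picture is toric, with one boundary arc labelled $\mu_{kv}$. Delete the walls of $S$ and $F_i$ there, and extend the wall between $M_k$ and $M_{w_i}$ to this arc. The disc bundle restores the neighborhood of $S$ in $X_k$. So $Y_k$ is unchanged and $S$ is omitted from $B_k$. In $Y_{w_i}$ the curve $F_i$ is blown down. Lemma \ref{descend} gives (M3). One piece has been discarded, and the dual complex has changed by collapses.

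\subsection{$L_v=0$}

By (G), the image of $\cP$ in $H^2(X_v;\R)$ is the line spanned by $H_v$. This image contains every class orthogonal to all double curves, so the double curves span $H^2(X_v;\R)$. It also contains the restriction of $\xi_w$ for each neighbor $X_w$. This restriction is a sum of disjoint double curves and a positive multiple of $H_v$, so each of these curves has positive square. Since $b^+=1$, there is only one of them.

Hence $b_2(X_v)=1$ and any two double curves meet. They are all null, so by \eqref{adj} they are spheres with at most one triple point. Since $H_2(Y_v;\Q)$ is spanned by spheres and $b^+=1$, the uniruled manifold $Y_v$ is rational. In particular $K^2=10-b_2(Y_v)$. By \eqref{adj} there are two cases:
\begin{enumerate}
\item[(a)] $D_v$ is one sphere $C$, with at most three singular points;
\item[(b)] $D_v$ is two spheres meeting once, each with at most one singular point.
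\end{enumerate}

\begin{lemma}
In case {\rm(a)} there are at most two singular points.
\end{lemma}

\begin{proof}
Suppose there are three, of orders $r_i$. Then $\sum1/r_i>1$ by \eqref{adj}. In the neighbor $Y_w$, the curve $C$ and its chains form a negative definite component of $B_w$. The square of $C$ in $Y_w$ is at most $-2$, since otherwise $C_w^2\ge-1+\sum1/r_i>0$.

As $\cK\cdot C<0$ and $C_v^2>0$, we have $a_v>a_w$. So all weights on this component are at least $1$. The effective divisor $Z=\sum(\ell-1)C'$ on this component has $Z\cdot C'=K\cdot C'\ge0$ for each of its curves $C'$. Negative definiteness gives $Z=0$, and so $a_v-a_w=1$.

In $Y_v$ we can now take $u=(1,0)$ and $\mu_{vw}=(-1,r_i)$ at each singular point. Each chain is a single curve $G_i$ of square $-r_i$ and weight $0$. Thus $K=-2C-G_1-G_2-G_3$, and adjunction gives $C^2=-1$ in $Y_v$. It follows that $K^2=8-\sum r_i\le2$. But $b_2(Y_v)=4$, so $K^2=6$.
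\end{proof}

So $B_v$ is a linear chain with $b^+=1$. Let $b$ be its number of curves, and let $u_1,u_2$ be its end vectors. They satisfy $\ell(u_1)=\ell(u_2)=1$.

In case (b) the intersection form of the chain is degenerate and $b_2(Y_v)=b-1$. The total angle is $2\pi$, so $u_1=u_2$.

In case (a) the form is non-degenerate and $b_2(Y_v)=b$. The total angle lies between $\pi$ and $2\pi$. Add the $m$ lattice points lying strictly between $u_2$ and $u_1$ on the line $\ell=1$. This gives the fan of a smooth projective toric surface with $b_2=b+m$. Its canonical class is $\sum(\ell(\rho)-1)D_\rho$, which is supported on the chain and has the same coefficients as \eqref{K}. The two rational surfaces thus have the same $K^2$. So $m=0$ and $u_1,u_2$ is a basis.

Two smooth subdivisions of a sector are related by blow-ups and blow-downs. We can therefore transform $B_v$ into one $+1$-sphere in case (a), or two $+1$-spheres meeting once in case (b). This changes neither $M_v$ nor $b_2-b$, so the resulting manifold has $b_2=1$. By \cite{M1} it is $\CP^2$ with one or two lines. Hence $M_v$ is $B^4$ or $S^1\times B^3$.

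The same holds for the corresponding region in the toric surface with the fan just described, and this region has the same boundary with its torus action. Every diffeomorphism of $S^3$ extends over $B^4$ \cite{C}, and every diffeomorphism of $S^1\times S^2$ extends over $S^1\times B^3$ \cite{LP}. So the torus action on $\partial M_v$ extends over $M_v$. In case (a) the quotient has two boundary arcs labelled $u_1,u_2$, meeting at a fixed point. In case (b) it has one arc labelled $u_1$.

In case (a), delete the wall and merge $M_v$ into its neighbor. There $C$ and its chains are contracted to a smooth point. In case (b), delete both walls and extend the third wall at their corner to the boundary arc. The two curves have negative square in the neighboring pieces, so the new cones are strictly convex, and the curves are contracted there. In both cases Lemma \ref{descend} gives (M3). One piece has been discarded, and the dual complex has changed by collapses.

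This completes the proof of Proposition \ref{step}, and hence of Theorem \ref{kulikov}.

\section{The Structure of $M$\label{final}}

We now prove Theorem \ref{main}. Take the model given by Theorem \ref{kulikov} and drop the primes from the notation. A piece with $D_v\ne\emptyset$ has $K\cdot\omega<0$ and is uniruled. No piece which is not uniruled was discarded, and blowing up or down does not change its minimal model.

If there are no double curves, there is one piece. It is diffeomorphic to $M$, so it is minimal and not uniruled. It is the minimal model of one of the original pieces, and all the others were uniruled. This is case (2) of the theorem.

Assume then that there are double curves. All original pieces were uniruled. By adjunction, every double curve is a torus without triple points or a sphere with two.

\subsection{No triple points}

The dual complex is a tree. We may therefore rescale the symplectic forms so that the areas of the tori match. Then $M$ is an iterated symplectic sum \cite{G}. Choose one torus $T$ and perform all the other sums first, so that $M=Z_1\#_TZ_2$.

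In a sum, $K\cdot\omega$ is the total of the values on the summands plus twice the area of the gluing surface (see the proof of Theorem 3.1 in \cite{U}). Hence $K_{Z_i}\cdot\omega=-\omega(T)<0$, and both $Z_i$ are uniruled. If one were an $S^2$-bundle with section $T$, then $M$ would be diffeomorphic to the other, which is impossible. Since $M$ is spin, the sum is relatively minimal and $M$ is not the Enriques surface. Theorem \ref{usher} now gives case (1).

\subsection{Triple points}

If $D_v$ has a node, it has a connected component $Z$ which is a cycle of spheres. We claim that $Z'=D_v-Z$ is empty.

The class $-Z'=K+Z$ has Seiberg--Witten dimension $Z'\cdot(Z'+K)=0$. Its wall crossing number is $\pm1$ \cite{LL1}. This holds for every class if $X_v$ is rational. If $X_v$ is ruled over a surface of genus $h>0$ with fiber $f$, then $Z\cdot f=0$, and the number is $\pm(1+(K+Z)\cdot f)^h=\pm1$. So by \cite{T}, either $-Z'$ or $K+Z'=-Z$ is represented by a $J$-curve. Both have negative area unless $Z'$ is empty, which proves the claim. Since $K\cdot f=-2$, it also follows that $X_v$ is rational.

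The dual complex is connected, so every piece is a rational surface with an anticanonical cycle of spheres. By Li--Mak \cite{LM}, each such pair is deformation equivalent to a holomorphic one. By Proposition 1.3 of \cite{GHK}, after blowing up nodes it is obtained from a toric pair by blowing up smooth points of the boundary. Blowing up a node does not change $M_v$. Each of the other blow-ups attaches a Lefschetz handle to $T^2\times D^2$ along an essential curve in a fiber \cite{S2}. Thus $M_v$ has a relatively minimal genus one Lefschetz fibration over a disc. Symplectic versions of such fibrations are constructed in \cite{LMN} and, for K\"ahler degenerations of K3 surfaces, in \cite{CG}.

Each wall is a circle bundle over an annulus. On it the torus fibers are the preimages of concentric circles, from whichever side the wall is viewed. So the fibrations fit together to a genus one Lefschetz fibration $M\to\Sigma$. The closed surface $\Sigma$ is homeomorphic to the dual complex, so it is $S^2$ or $\R\mathbb P^2$. The number of singular fibers is $\chi(M)$, which is $0$ or $24$.

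If it is $0$, then $M$ or a double cover of $M$ is a torus bundle over $S^2$. Such a bundle is $T^2\times S^2$ or has $b_1=1$, and neither admits a symplectic form with $c_1=0$. Hence $\chi(M)=24$. If $\Sigma=\R\mathbb P^2$, a double cover of $M$ would have $c_1=0$ and Euler characteristic $48$, which is impossible. So $M$ is a relatively minimal genus one Lefschetz fibration over $S^2$ with $24$ singular fibers. By Moishezon's classification \cite{Mo}, it is diffeomorphic to the K3 surface. This completes the proof of Theorem \ref{main}.

\end{document}
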